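\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Aout}{\overrightarrow{\Ac}}
\newcommand{\Aboth}{\overleftrightarrow{\Ac}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title{Bargmann--Fock percolation in dimension two\\ Arm events and Kesten's scaling relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the level sets of the planar Bargmann--Fock field at and near the critical level. We show that alternating arm probabilities are quasi-multiplicative, and we prove Kesten's scaling relations, up to multiplicative constants, for the correlation length, the density of the unbounded cluster and the mean cluster size.

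The field is analytic, so it has no spatial Markov property, and no BK inequality is available. Our main tool is a separation lemma which uses neither. It reroutes the arms one at a time, on rapidly decreasing scales. A locality property then transfers arm estimates from a localized field to the original one.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Bargmann--Fock field, the centered Gaussian function $f$ on $\Rb^2$ with covariance $\Eb[f(x)f(y)]=e^{-\|x-y\|^2/2}$. Given a level $\ell$, call $x$ \emph{black} if $f(x)+\ell>0$ and \emph{white} if $f(x)+\ell<0$. An unbounded black cluster exists exactly when $\ell>0$.

Our goal is to describe the model at a small level $\ell>0$ in terms of arm probabilities at $\ell=0$, as Kesten \cite{Ke} did for Bernoulli percolation.

\subsection{Background: Bargmann--Fock percolation}

Following Bogomolny and Schmit \cite{BS}, the sign clusters of smooth planar Gaussian fields are expected to belong to the universality class of Bernoulli percolation. The Bargmann--Fock field is the standard test case. Beffara and Gayet \cite{BG} proved Russo--Seymour--Welsh (RSW) estimates at level $0$, and Rivera and Vanneuville \cite{RV} showed that this level is critical. Muirhead and Vanneuville \cite{MV} bounded the near-critical window between two different powers of the scale. Garban and Vanneuville \cite{GV} proved noise sensitivity, and Dewan and Muirhead \cite{DM} obtained inequalities for critical exponents.

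Kesten's relations identify the near-critical quantities up to constants, and so give equalities between exponents. They rest on arm separation and quasi-multiplicativity (see \cite{No}). They have been extended to Voronoi percolation \cite{Va}, where the colors are independent given the tiling, and to the random-cluster model \cite{DCM}, which has a domain Markov property. A model-independent separation statement, based on an exploration algorithm, was recently given in \cite{GMM} and applied there to the random-cluster model. To our knowledge, neither four-arm quasi-multiplicativity nor Kesten's relations were known for the Bargmann--Fock field.

\subsection{Motivation: relation to arm events in the loop soup}

There are two obstacles. First, the field in one annulus determines the field everywhere. Mixing estimates have an additive error, which exceeds the arm probability when the outer radius is very large. Second, the classical proof of separation explores a crossing and then connects to it from an independent unexplored region. This is not possible for a smooth field, even one with finite range, because the exploration also reveals information on a neighborhood of the crossing.

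Gao, Nolin and Qian \cite{GNQ} faced the first obstacle for the random walk loop soup. Their idea is to combine a separation lemma with surgery to show that an arm probability is controlled, up to a \emph{multiplicative} constant, by that of a localized event. Localized events are independent across scales, which leads to quasi-multiplicativity. We follow this plan. Their surgery is performed on random walk loops, which have a Markov property. Ours is performed on the arms themselves, and is made possible by a bound on the number of small boxes that an arm cannot avoid. This also removes the second obstacle.

That bound adapts Garban's proof of Kesten's four-arm inequality \cite[Appendix B]{SS}, see also \cite{BN,OS}. Its use for separation and for counting clusters appears to be new. The induction over scales in Section~\ref{sec:sep} is Kesten's \cite{Ke,No}, and the sum over the last bad scale in Section~\ref{sec:qm} is in the spirit of \cite{Va}.

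\subsection{Main results: from arm events to scaling relations}

Let $B_r=[-r,r]^2$, and let $A_{r,R}$ be the closed annulus between $\partial B_r$ and $\partial B_R$. For even $j$, let $\Ac_j(r,R)$ be the event that $j$ disjoint paths of alternating colors cross $A_{r,R}$. For $j=1$ we ask for one crossing of a prescribed color. Write $\pi_j^\ell(r,R)$ for the probability of $\Ac_j(r,R)$ at level $\ell$. For a small constant $\eps_0>0$ and $\ell\ge0$, the \emph{correlation length} is
\[
L(\ell):=\inf\{n\in\{1,2,4,\dots\}:\ \Pb_\ell(\text{a white path crosses }A_{n,2n})\le\eps_0\}.
\]
By \cite{BG}, if $\eps_0$ is small then $L(0)=\infty$ and $L(\ell)\to\infty$ as $\ell\searrow0$.

\begin{itemize}
\item \emph{Separation}. Below $L(\ell)$, the expected number of clusters crossing $A_{s,2s}$ is bounded (Proposition~\ref{prop:tight}). For a localized version of the field, arms can be made to land in prescribed cones at a bounded cost (Proposition~\ref{prop:sep}).

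\item \emph{Locality}. Localizing the field changes $\pi_j^\ell(r,R)$ by a factor $1+O(e^{-c\sqrt r})$, uniformly in $R\le L(\ell)$ (Proposition~\ref{prop:loc}).

\item \emph{Quasi-multiplicativity}. These two properties yield the following.
\begin{theorem}\label{thm:qm}
Let $j$ be $1$ or even. There is $r_0$ such that, uniformly in small $\ell\ge0$ and $r_0\le r\le s\le R\le L(\ell)$,
\[
\pi_j^\ell(r,R)\asymp\pi_j^\ell(r,s)\,\pi_j^\ell(s,R).
\]
\end{theorem}

\item \emph{Scaling relations}. Fix $r_0$ large and put $\pi_j(R):=\pi_j^0(r_0,R)$. Let $\theta(\ell)$ be the probability that the origin lies in an unbounded black cluster. Let $\chi(\ell)$ be the expected area of its white cluster, which is also the expected area of its black cluster at level $-\ell$.
\begin{theorem}\label{thm:main}
As $\ell\searrow0$, with $L=L(\ell)$,
\[
\ell\,L^2\,\pi_4(L)\asymp1,\qquad\theta(\ell)\asymp\pi_1(L),\qquad\chi(\ell)\asymp L^2\pi_1(L)^2.
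\]
Moreover, for $j=1$ or $j$ even, $\pi_j^\ell(r,R)\asymp\pi_j^0(r,R)$ uniformly in $r_0\le r\le R\le L$.
\end{theorem}
\end{itemize}

In particular, if $\pi_j(R)=R^{-\alpha_j+o(1)}$ for $j=1,4$, then the exponents of $L$, $\theta$ and $\chi$ exist, and are
\[
\nu=\frac1{2-\alpha_4},\qquad\beta=\alpha_1\nu,\qquad\gamma=(2-2\alpha_1)\nu.
\]
The conjectured values $\alpha_1=5/48$ and $\alpha_4=5/4$, which we do not prove, would give $4/3$, $5/36$ and $43/18$.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} introduces the localized field and collects standard tools. In Section~\ref{sec:cut} we count cut boxes and crossing clusters. Section~\ref{sec:sep} contains the separation lemma. Locality and Theorem~\ref{thm:qm} are proved in Section~\ref{sec:qm}, and Theorem~\ref{thm:main} in Section~\ref{sec:scal}.

\section{Preliminaries}\label{sec:prelim}

We fix notation in Section~\ref{ss:not}, define the fields in Section~\ref{ss:fields}, and gather their basic properties in Section~\ref{ss:elem}.

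\subsection{Notation and conventions}\label{ss:not}

We write $\|\cdot\|$ for the Euclidean norm and $|\cdot|$ for the sup norm, which is used for distances. Translates are denoted by $B_r(z)$ and $A_{r,R}(z)$. The \emph{unit squares} are $S_z=z+[0,1]^2$, $z\in\Zb^2$. A number is \emph{dyadic} if it is an integer power of $2$. A \emph{cluster} of a set $D$ is a path component of its black points or of its white points. Let $N(r,R)$ be the number of clusters of $A_{r,R}$ which cross it. For $r\ge R$, arm events hold by convention.

Throughout, $\ell\ge0$ is small and \emph{all radii are at most a fixed multiple of $L(\ell)$}, except in Lemma~\ref{lem:reg}, in \eqref{eq:dec} and in Section~\ref{ss:theta}. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may depend on this multiple, on $j$ and on $\eps_0$. They never depend on $\ell$, on the radii, or on the drift $\psi$ introduced next.

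\subsection{White noise and the localized field}\label{ss:fields}

We use the representation $f=q*W$, where $W$ is a white noise and $q(x)=\sqrt{2/\pi}\,e^{-\|x\|^2}$. The functions $k_z:=(2\pi)^{-1/2}q*\ind_{S_z}$ are positive and sum to $1$.

It is useful to let the level vary in space. For $\psi\in[0,\ell]^{\Zb^2}$, let $\Pb_\psi$ be the law under which $W$ has drift $(2\pi)^{-1/2}\psi_z$ on $S_z$. Then $f=q*W$ is a Bargmann--Fock field plus $\sum_z\psi_zk_z$, and \emph{from now on colors are given by the sign of the field}. The constant drift $t$ gives the model at level $t$, with law $\Pb_t$. We write $\Pb$ for an arbitrary $\Pb_\psi$. This family of laws is stable under translations of $\Zb^2$, and under each of them the noise in disjoint sets is independent.

The variables $Z_z:=W(S_z)-\Eb[W(S_z)]$ are standard Gaussian. For finitely supported $\psi$ and any event $E$, the Cameron--Martin formula gives
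\begin{equation}\label{eq:russo}
\frac{d}{dt}\Pb_{\psi_0+t\psi}(E)=(2\pi)^{-1/2}\sum_z\psi_z\,\Eb_{\psi_0+t\psi}[Z_z\ind_E].
\end{equation}

Fix a smooth $\varphi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The \emph{localized field} is
\[
g(x):=\int q(x-y)\,\varphi\Big(\frac{\|x-y\|}{(1+\|x\|^2)^{1/4}}\Big)\,W(dy).
\]
For $|x|\ge1$, the value $g(x)$ involves only the noise within distance $2\sqrt{|x|}$ of $x$. Objects defined from $g$ carry a tilde, such as $\wt\Ac_j$ and $\wt N$. We also use $f_s:=q*(\ind_{B_{4s}}W)$.

\subsection{Elementary results}\label{ss:elem}

\subsubsection*{Positive association}

Gaussian fields with nonnegative covariances are positively associated \cite{Pi}. Our kernels are nonnegative, so this FKG inequality holds for $f$ and $g$, also conditionally on the noise in any set. It has the following usual extension.

\begin{lemma}\label{lem:fkg}
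Let $E^+,F^+$ be increasing and $E^-,F^-$ be decreasing events for $g$. Suppose that there are disjoint sets $U^+,U^-$ such that $F^\pm$ involves only the noise in $U^\pm$, and $E^\pm$ does not involve the noise in $U^\mp$. Then
\[
\Pb(E^+\cap E^-\cap F^+\cap F^-)\ge\Pb(E^+\cap E^-)\,\Pb(F^+)\,\Pb(F^-).
\]
\end{lemma}

\begin{proof}
Given the noise outside $U^+\cup U^-$, the pairs $(E^+,F^+)$ and $(E^-,F^-)$ are independent. Apply FKG to each pair and integrate.
\end{proof}

\subsubsection*{Stability of the coloring}

Following \cite{NS}, define the \emph{margin} of a smooth function $h$ on a unit square as the smallest of the following: $|h|+\|\nabla h\|$ on the square, $|h|$ plus the modulus of the tangential derivative on its sides, and $|h|$ at its corners. On a union of squares, take the minimum. We use the norm $\|h\|_{C^1}=\sup(|h|+\|\nabla h\|)$.

Two functions are \emph{equivalent} on a finite union of unit squares if a homeomorphism preserving every square, side and corner maps one coloring to the other. All arm and crossing events with integer coordinates then agree. This is the case if, on each square, $\|h-h'\|_{C^1}$ is less than the margin of $h$. Indeed, $h_t=(1-t)h+th'$ then has positive margin for all $t\in[0,1]$. A partition of unity gives a vector field $v_t$, tangent to the sides and zero near the corners, with $\partial_th_t+v_t\cdot\nabla h_t=0$ on $\{h_t=0\}$. Its flow is the required homeomorphism.

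\begin{lemma}\label{lem:reg}
There are a constant $s_0$ and events $\Bc(s)$, for dyadic $s\ge s_0$, such that $\Bc(s)$ involves only the noise in $B_{8s}$ and $\Pb(\Bc(s))\le Ce^{-c\sqrt s}$, with the following property. Let $\Sc$ be the smallest dyadic $s\ge s_0$ such that no $\Bc(s')$ with $s'\ge s$ occurs. Then for every dyadic $s\ge\Sc$:
\begin{enumerate}
\item[(a)] $f$ is equivalent to $f_s$ on $B_{2s}$;
\item[(b)] on every $A_{s,R}$, $f$ is equivalent to $g$, and to $f+tk_0$ for all $|t|\le10s$;
\item[(c)] $|Z_0|\le s$ and $\sup_{B_s}|f|\le2s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta_s=e^{-\sqrt s}$. Let $\Bc(s)$ be the event that one of the following fails:
\begin{gather*}
f_s\text{ has margin at least }10\eta_s\text{ on }B_{2s},\qquad|Z_0|+\sup\nolimits_{B_s}|f_s|\le s,\\
\|f_{2s}-f_s\|_{C^1(B_{2s})}\le\eta_s,\qquad\|g-f_s\|_{C^1(A_{s,2s})}\le\eta_s.
\end{gather*}
By the Sobolev embedding $H^3\subset C^1$ and the decay of $q$, both $\|f-f_s\|_{C^1(B_{2s})}$ and $\|f-g\|_{C^1(A_{s,2s})}$ have expectation at most $Ce^{-cs}$. With Gaussian tail bounds, this handles the last three conditions.

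For the first one, it suffices to show that the margin of $f$ on a unit square is at most $t$ with probability $O(t^{1/2})$. Outside an event of that probability, the $C^2$ norm of $f$ on the square is at most $t^{-1/4}$. If then $|f|+\|\nabla f\|\le t$ at some point, the set where this sum is at most $Ct$ has area at least $ct^{5/2}$. Its expected area is $O(t^3)$, as $(f,\nabla f)$ has a bounded density. On a side, the corresponding lengths are $ct^{5/4}$ and $O(t^2)$. Markov's inequality gives the claim, the corners being immediate.

Now let $s\ge\Sc$. Summing over dyadic $s'\ge s$ gives $\|f-f_s\|_{C^1(B_{2s})}\le2\eta_s$, which proves (a) and (c). On $A_{s',2s'}$ with $s'\ge s$, the margin of $f$ is at least $8\eta_{s'}$, while $\|f-g\|_{C^1}\le3\eta_{s'}$ and $\|10s\,k_0\|_{C^1}\le\eta_{s'}$. This proves (b).
\end{proof}

We write $g_z$, $\Bc_z(s)$ and $\Sc_z$ for the same objects centered at $z\in\Zb^2$. By (a), if $E_1,E_2,E_3$ are arm or crossing events for $f$ in boxes $B_{2s}(z_i)$, and the boxes $B_{4s}(z_i)$ are disjoint, then
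\begin{equation}\label{eq:dec}
\Pb(E_1\cap E_2\cap E_3)\le\Pb(E_1)\Pb(E_2)\Pb(E_3)+Ce^{-c\sqrt s},
\end{equation}
and likewise for two events.

\subsubsection*{Crossing estimates}

We use the theorem of K\"ohler-Schindler and Tassion \cite{KST}. For each aspect ratio there is an increasing homeomorphism $h$ of $[0,1]$ such that, for every positively associated bond percolation on $\Zb^2$ invariant under the symmetries of the lattice, a rectangle which is crossed the short way with probability $p$ is crossed the long way with probability at least $h(p)$.

\begin{lemma}[RSW]\label{lem:rsw}
For $f$, a rectangle of bounded aspect ratio is crossed the long way by a given color with probability at least $c$. For $\delta>0$ and $s\ge s(\delta)$, the same holds for $g$ and rectangles in $A_{\delta s,s/\delta}$ with sides at least $\delta s$, with $c$ independent of $\delta$.
\end{lemma}

\begin{proof}
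By monotonicity in $\psi$, it is enough to treat black at level $0$, which is \cite{BG}, and white at level $\ell$. For dyadic $n<L(\ell)$, an $n\times4n$ rectangle has a short white crossing with probability at least $\eps_0/4$. Apply \cite{KST} to the entirely white edges of $2^{-m}\Zb^2$, and let $m\to\infty$. The crossing probabilities converge because the white set is open. Other rectangles follow by FKG. The statement for $g$ follows from Lemma~\ref{lem:reg}(b).
\end{proof}

\subsubsection*{Pivotal boxes}

\begin{lemma}\label{lem:piv}
Consider an arm event in an annulus containing $B_m(z)$. If it can be destroyed by recoloring the interior of $B_u(z)$, $u<m$, then two clusters of the same color cross $A_{u,m}(z)$. For a function of positive margin, this gives four alternating arms in $A_{u,m}(z)$.
\end{lemma}

\begin{proof}
Otherwise, an arm which enters $B_u(z)$ can be rerouted, with the same endpoints, through the only crossing cluster of its color. For the second claim, the zero set consists of smooth curves transverse to the boundary, each with a black and a white side. Two crossing clusters of one color are therefore separated on both sides by crossings of the other color.
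\end{proof}

\section{Cut boxes}\label{sec:cut}

In Section~\ref{ss:cut} we show that few small boxes are unavoidable for a given connection. In Section~\ref{ss:tight} we deduce a bound on the number of crossing clusters, which for Bernoulli percolation comes from the BK inequality.

\subsection{Counting cut boxes}\label{ss:cut}

Let $\delta$ be small and dyadic, and let $s\ge s(\delta)$ be dyadic and large. Put $U:=A_{2s,6s}$, and let $\Fc$ be generated by the noise outside $U$. It determines $g$ outside the interior of $A_{s,8s}$.

A \emph{connection} is an event of the form
\[
E=\{\text{for $g$, a path of a given color joins $K$ to $K'$ within $D$}\},
\]
where $D$ is bounded and $K$ is disjoint from the interior of $A_{s,8s}$. The color and the sets may depend on the noise outside $U$. A \emph{$\delta$-box} is a box $B_{4\delta s}(z)$ with $z\in\delta s\Zb^2\cap A_{3s,5s}$. It is a \emph{cut box} for $E$ if $E$ occurs and every path realizing $E$ meets it.

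\begin{proposition}\label{prop:cut}
There are $c,C>0$, independent of $\delta$, such that for every connection $E$,
\[
\Eb[\text{number of cut $\delta$-boxes for }E\mid\Fc]\le C\delta^{-1+c}.
\]
\end{proposition}

A crossing of $A_{3s,5s}$ meets at least of order $\delta^{-1}$ boxes, so most of them can be avoided individually. For the proof, suppose that the color is black. Take a coset of $20\delta s\Zb^2$ in $\delta s\Zb^2$, and divide $U$ into the \emph{cells} $U\cap B_{10\delta s}(z)$, with $z$ in this coset.

\begin{lemma}\label{lem:alg}
Given $\Fc$, some algorithm determines $E$ by revealing the noise one cell at a time, in such a way that a cell whose center is at distance at least $us$ from $U^c$, $u\le1$, is revealed with conditional probability at most $C(\delta/u)^c$.
\end{lemma}

\begin{proof}
Call a point \emph{known} if it is at distance more than $\delta s$ from all unrevealed cells. The value of $g$ there is determined. As long as a black path of known points starting in $K$ comes within distance $2\delta s$ of an unrevealed cell, reveal the first such cell. At the end, every black path from $K$ consists of known points, so $E$ is determined.

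If the cell of $z$ is revealed, a black path crosses $A_{20\delta s,us/2}(z)$. This event is independent of $\Fc$. It is prevented by a white circuit in any one of order $\log(u/\delta)$ separated annuli. These circuits are independent, and Lemma~\ref{lem:rsw} applies to each.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
We work conditionally on $\Fc$. It suffices to count the $\delta$-boxes centered in one coset. Let $Y_z$ be the indicator that a white circuit in $A_{5\delta s,9\delta s}(z)$ surrounds $z$. It involves only the cell of $z$, and $p_z:=\Eb Y_z\ge c$. Let $E_z$ be the event that $E$ is realized by a path avoiding $B_{4\delta s}(z)$. On $\{Y_z=1\}$ the events $E$ and $E_z$ coincide, so FKG gives $\Eb[\ind_EY_z]=\Eb[\ind_{E_z}Y_z]\le p_z\Pb(E_z)$. Hence
\begin{equation}\label{eq:cov}
\Eb[\ind_E(p_z-Y_z)]\ge p_z\,\Pb(E\setminus E_z)\ge c\,\Pb(B_{4\delta s}(z)\text{ is a cut box}).
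\end{equation}

Let $V_z$ be the indicator that the cell of $z$ is revealed. The variable $\ind_E(1-V_z)$ does not depend on the noise in that cell, so the left side of \eqref{eq:cov} equals $\Eb[\ind_EV_z(p_z-Y_z)]$. The sum $\sum_zV_z(p_z-Y_z)$ is the final value of a martingale indexed by the steps of the algorithm. By Cauchy--Schwarz and Lemma~\ref{lem:alg} with $u=1$,
\[
\sum_z\Eb[\ind_E(p_z-Y_z)]\le\Big(\sum_z\Eb V_z\Big)^{1/2}\le C\delta^{-1+c}.\qedhere
\]
\end{proof}

\subsection{Consequence: number of crossing clusters}\label{ss:tight}

\begin{proposition}\label{prop:tight}
For dyadic $s\ge1$, we have $\Eb[N(s,2s)]\le C$. Consequently, $\Pb(\wt N(s,2s)>n)\le C/n+Ce^{-c\sqrt s}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: A contraction for $g$.} Call the crossing clusters of $A_{s/2,s}$ \emph{sources}. They are determined by $\Fc$. For a source $K$, let $X_K$ be the number of cut $\delta$-boxes for its connection to $\partial B_{8s}$ in $A_{s/2,8s}$. Let $H_K(\rho)$ be the set of points of $\partial B_\rho$ joined to $K$ within $A_{s/2,\rho}$. We let $\rho$ range over the multiples of $10\delta s$ in $[3.5s,4.5s]$.

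Choose one source in each crossing cluster of $A_{s/2,8s}$. For a given $\rho$, the corresponding sets $H_K(\rho)$ belong to disjoint connected sets which all reach the inner boundary. By planarity they lie in disjoint arcs of $\partial B_\rho$, so at most $C/\delta$ of them have diameter greater than $\delta s$. Thus, with at most $C\delta^{-2}$ exceptions, the chosen sources have $H_K(\rho)$ of diameter at most $\delta s$ for every $\rho$. Such a set is contained in a $\delta$-box, which is then a cut box, so $X_K\ge c/\delta$. It follows that $\wt N(s/2,8s)\le C\delta^{-2}+C\delta\sum_KX_K$, and Proposition~\ref{prop:cut} gives
\begin{equation}\label{eq:contr}
\Eb[\wt N(s/2,8s)\mid\Fc]\le C\delta^{-2}+C\delta^c\,\wt N(s/2,s).
\end{equation}

\textbf{Step 2: Iteration for $f$.} On a line, $f$ extends to an entire function. By Jensen's formula, its number of zeros on a unit segment has a bounded second moment. Since $N':=N(s/2,s)$ is at most one plus the number of zeros on $\partial B_s$, we get $\Eb[N'^2]\le Cs^2$. The events $\{N'>s^2\}$ and $\{\Sc>s/2\}$ therefore contribute $O(1)$ to the mean of $N(s/2,8s)\le N'$. Integrating \eqref{eq:contr} over $\{\wt N(s/2,s)\le s^2\}$ and using Lemma~\ref{lem:reg}(b), we obtain
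\[
\Eb[N(s/2,8s)]\le C\delta^{-2}+C\delta^c\,\Eb[N'].
\]

Let $n(s):=\sup_\psi\Eb_\psi[N(s/2,8s)]$. Cover $\partial B_{3s/4}$ by a bounded number of boxes $B_{s/64}(z)$ centered on it. Each cluster counted by $N'$ contains a crossing cluster of some $A_{s/64,s/4}(z)$, so $\Eb[N']\le Cn(s/32)$. For $\delta$ fixed and small enough, we get $n(s)\le C+\frac12n(s/32)$ for all large $s$. As $n(s)\le Cs$ in any case, $n$ is bounded, and so is $\Eb[N']$. The last assertion follows from Lemma~\ref{lem:reg}.
\end{proof}

\section{Separation lemma}\label{sec:sep}

In this section $j$ is even, radii are dyadic, and all events refer to $g$. We state the result and reduce it to a one-step estimate in Section~\ref{ss:al}. That estimate is proved in Section~\ref{ss:surg}.

\subsection{Aligned arms}\label{ss:al}

For $1\le i\le j$, let $T_i$ be the cone with apex $0$, direction $2\pi i/j$ and opening $\pi/j$. We assign the color black to even indices and white to odd ones. A family of arms is \emph{aligned} in an annulus if, within that annulus, each arm stays in the cones of its own color. Let $\Aout(r,R)$ be the event that $\wt\Ac_j(r,R)$ is realized by arms aligned in $A_{R/2,R}$. For $\Aboth(r,R)$, we also require alignment in $A_{r,2r}$.

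\begin{proposition}[Separation]\label{prop:sep}
There is $r_0$ such that $\Pb(\wt\Ac_j(r,R))\le C\,\Pb(\Aboth(r,R))$ for $r_0\le r\le R/2$.
\end{proposition}

The proof uses two lemmas.

\begin{lemma}\label{lem:glue}
There is $c_1>0$ such that the following holds for large $r$. We have $\Pb(\Aboth(r,2r))\ge c_1$. Doubling $R$ in $\Aout(r,R)$ or $\Aboth(r,R)$, or halving $r$ in $\Aboth(r,R)$, multiplies the probability by at least $c_1$. Finally, for $2r\le s\le R/4$,
\[
\Pb(\Aboth(r,R))\ge c_1\,\Pb(\Aboth(r,s))\,\Pb(\Aboth(2s,R)).
\]
\end{lemma}

\begin{lemma}\label{lem:step}
For every $\eps>0$ there is $C(\eps)$ such that, if all radii are large enough depending on $\eps$,
\begin{align}
\Pb(\wt\Ac_j(r,8s))&\le C(\eps)\,\Pb(\Aout(r,16s))+\eps\,\Pb(\wt\Ac_j(r,s/4))&&(s\ge8r),\label{eq:out}\\
\Pb(\Aout(s,R))&\le C(\eps)\,\Pb(\Aboth(s/2,R))+\eps\,\Pb(\Aout(32s,R))&&(64s\le R).\label{eq:in}
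\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Take $\eps=c_1^6/2$. Let $u_k=\Pb(\wt\Ac_j(r,2^kr))$ and $v_k=\Pb(\Aout(r,2^kr))$. For $k\ge7$, \eqref{eq:out} gives $u_k\le u_{k-1}\le Cv_k+\eps u_{k-6}$, and Lemma~\ref{lem:glue} gives $v_k\ge c_1^6v_{k-6}$. Hence
\[
\frac{u_k}{v_k}\le C+\frac12\,\frac{u_{k-6}}{v_{k-6}}.
\]
For $1\le k\le6$ the ratio is at most $c_1^{-6}$, so it is bounded. The same argument applies to $u_k=\Pb(\Aout(2^{-k}R,R))$ and $v_k=\Pb(\Aboth(2^{-k}R,R))$, using \eqref{eq:in}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
The first claim follows from RSW and independence of the cones. On $\Aout(r,R)$, alternation forces exactly one arm to end in each cone. So this event is the intersection of an increasing event $E^+$, which asks for an admissible black path to each black cone, and a similar decreasing event $E^-$.

Let $F^+$ ask, in each black cone $T_i$, for a black path between the two sides of the cone within $A_{3R/4,R}$, and for a black radial crossing of $T_i\cap A_{3R/4,2R}$. Define $F^-$ likewise. The four events together imply $\Aout(r,2R)$, and Lemmas~\ref{lem:fkg} and~\ref{lem:rsw} apply. The other extensions are identical. For the last claim, the two events on the right are independent, and we use a transversal path near each of the radii $s$ and $2s$, joined by a radial crossing.
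\end{proof}

\subsection{Surgery on the arms}\label{ss:surg}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We first prove \eqref{eq:out}, with $U$ and $\Fc$ as in Section~\ref{ss:cut}.

\medskip
\textbf{Step 1: Setup.} The \emph{sources} are now the crossing clusters of $A_{r,s}$. They are determined by $\Fc$, and there are at most $\wt N(s/2,s)$ of them. By Proposition~\ref{prop:tight}, choose $n$ such that $\Pb(\wt N(s/2,s)>n)\le\eps/2$. This event is independent of $\wt\Ac_j(r,s/4)$.

We choose dyadic numbers $1=\delta_0>\delta_1>\dots>\delta_j$ in turn, with $\delta_i\le\delta_{i-1}/1000$. Consider all connections from a source to $\partial B_{8s}$ within
\[
A_{r,8s}\setminus(Q_1\cup\dots\cup Q_{i-1}),
\]
where each $Q_h$ is an arbitrary $\delta_h$-box. Call a $\delta_i$-box \emph{forbidden} if it is a cut box for one of them. If there are at most $n$ sources, the number of these connections is bounded in terms of $n$ and $\delta_{i-1}$. By Proposition~\ref{prop:cut} and Markov's inequality, we can take $\delta_i$ so small that, with conditional probability at least $1-\eps/(2j)$ given $\Fc$, fewer than $\delta_{i-1}/(100\delta_i)$ of the $\delta_i$-boxes are forbidden. Let $G$ be the event that this holds for all $i$. Since $\wt\Ac_j(r,s/4)\in\Fc$,
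\begin{equation}\label{eq:G}
\Pb(\wt\Ac_j(r,8s)\setminus G)\le\eps\,\Pb(\wt\Ac_j(r,s/4)).
\end{equation}

\textbf{Step 2: Rerouting.} Suppose that $\wt\Ac_j(r,8s)\cap G$ occurs. Take alternating arms $\gamma_1,\dots,\gamma_j$ in cyclic order, with $\gamma_i$ of the color assigned to $i$. They lie in distinct clusters of $A_{r,8s}$, and each starts in a source $K_i$. Put $\rho_0=4s$. For $i=1,\dots,j$ we do the following, assuming that $\gamma_i,\dots,\gamma_j$ cross $A_{r,8s}$ and avoid $Q_1,\dots,Q_{i-1}$.

For each multiple $\rho$ of $10\delta_is$ in $[\rho_{i-1}+\delta_{i-1}s/4,\ \rho_{i-1}+\delta_{i-1}s/2]$, consider the first point of $\gamma_i$ on $\partial B_\rho$, and a $\delta_i$-box whose center is within $\delta_is/2$ of it. These boxes are distinct, and there are more than $\delta_{i-1}/(100\delta_i)$ of them. Choose one which is not forbidden. Call it $Q_i$, call its center $z_i$, and let $\rho_i$ be the corresponding radius. Stop $\gamma_i$ when it first hits $\partial B_{\rho_i}$. For each $h>i$, replace $\gamma_h$ by a crossing of $A_{r,8s}$ which starts in $K_h$ and avoids $Q_1,\dots,Q_i$. It exists because $Q_i$ is not forbidden.

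Let $Q_i':=B_{2\delta_is}(z_i)$. At the end, the following holds.
\begin{enumerate}
\item[(i)] Each $\gamma_i$ lies in $B_{\rho_j}$, ends in $B_{\delta_is}(z_i)$, and avoids $Q_h$ for all $h\ne i$. For $h<i$ this is by construction. For $h>i$, the box $Q_h$ is disjoint from $B_{\rho_i}\supseteq\gamma_i$.
\item[(ii)] The boxes $Q_i'$ are at mutual distance at least $\delta_js$, since the endpoint of $\gamma_h$ is outside $Q_i$ for $h>i$. Each extends at least $\delta_is/2$ beyond $B_{\rho_j}$, since $\rho_j\le\rho_i+0.6\,\delta_is$.
\item[(iii)] The boxes $Q_1',\dots,Q_j'$ appear in this cyclic order along $\partial B_{\rho_j}$. Indeed, each $\gamma_i$ has remained in its cluster. Prolonging it inside $Q_i'$ to $\partial B_{\rho_j}$ gives $j$ disjoint crossings of $A_{r,\rho_j}$ whose starting points are in cyclic order.
\end{enumerate}

\textbf{Step 3: Gluing.} After rescaling by $s$, the data $(z_i,\rho_i)_{i\le j}$ range over a finite set depending only on $\eps$ and $j$. Fix data satisfying (ii) and (iii). Let $E^+$ be the event that for every black index $i$, a black path joins $\partial B_r$ to $B_{\delta_is}(z_i)$ within $A_{r,\rho_j}\setminus\bigcup_{h\ne i}Q_h$. Define $E^-$ in the same way for white.

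By (ii) and (iii), we can join the outer part of each $Q_i'$ to $T_i\cap A_{8s,16s}$ by a polygonal corridor in $B_{8s}$ of width $c(\eps)s$. We keep each corridor at distance $c(\eps)s$ from $B_{\rho_j}$, and from the boxes $Q'_h$, corridors and cone pieces of the other indices. Let $F^+$ be the event that for every black $i$, a black circuit in $A_{\delta_is,2\delta_is}(z_i)$ surrounds $z_i$ and is joined in black to $\partial B_{16s}$, through $Q_i'$, the corridor and the cone. Define $F^-$ likewise. By RSW and FKG, $\Pb(F^\pm)\ge c(\eps)$.

The region examined by $F^\pm$ is at distance at least $c(\eps)s$ from those examined by $E^\mp$ and $F^\mp$, while the range of $g$ there is $O(\sqrt s)$. So Lemma~\ref{lem:fkg} applies. Each path to $B_{\delta_is}(z_i)$ meets the corresponding circuit, and hence
\[
\Pb(E^+\cap E^-)\le C(\eps)\,\Pb(\Aout(r,16s)).
\]
By Step 2, the events $E^+\cap E^-$ cover $\wt\Ac_j(r,8s)\cap G$. Summing over the data and adding \eqref{eq:G} proves \eqref{eq:out}.

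\medskip
\textbf{Step 4: Reversed direction.} For \eqref{eq:in}, remove the color of every point of $A_{R/2,R}$ which is not in a cone of its own color. This only restricts the domains $D$ of the connections, and it turns $\Aout(s,R)$ into an ordinary arm event. The sources are the crossing clusters of $A_{8s,R}$. Their number is at most $\wt N(8s,16s)$, which is independent of $\Aout(32s,R)\in\Fc$. Repeat Steps 1--3 with the arms run from $\partial B_R$ to $\partial B_s$, and with the radii $\rho_i$ decreasing from $4s$ by the same amounts. The stopped arms lie in $A_{\rho_j,R}$, the boxes $Q_i'$ extend into $B_{\rho_j}$, and the corridors lead to $T_i\cap A_{s/2,s}$.
\end{proof}

\section{Locality and quasi-multiplicativity}\label{sec:qm}

We return to $f$ in Section~\ref{ss:loc} and prove Theorem~\ref{thm:qm}. In Section~\ref{ss:four} we deduce that the four-arm exponent is less than $2$.

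\subsection{Locality property}\label{ss:loc}

Let $\wt\pi_j(r,R):=\Pb(\wt\Ac_j(r,R))$. For $r_0\le r\le s\le R$,
\begin{equation}\label{eq:qmg}
\wt\pi_j(r,R)\asymp\wt\pi_j(r,s)\,\wt\pi_j(s,R)\qquad\text{and}\qquad\wt\pi_j(r,R)\ge c\,(r/R)^C.
\end{equation}
Indeed, for even $j$, Proposition~\ref{prop:sep} and Lemma~\ref{lem:glue} show that changing a radius by a factor $2$ changes $\wt\pi_j$ by a bounded factor, and they give both lower bounds. For $j=1$, these facts follow from FKG and RSW, by adding circuits and radial crossings. The upper bound follows from the independence of $\wt\Ac_j(r,s)$ and $\wt\Ac_j(2s,R)$.

\begin{proposition}[Locality]\label{prop:loc}
For dyadic $r_0\le r\le R$,
\[
\Pb\big((\Ac_j(r,R)\cup\wt\Ac_j(r,R))\cap\{\Sc>r\}\big)\le Ce^{-c\sqrt r}\,\wt\pi_j(r,R).
\]
In particular, $\Pb(\Ac_j(r,R))=(1+O(e^{-c\sqrt r}))\,\wt\pi_j(r,R)$.
\end{proposition}

\begin{proof}
Suppose that $\Sc=s>r$ and that one of the two arm events occurs. Then $\Bc(s/2)$ occurs, and so does $\wt\Ac_j(8s,R)$ by Lemma~\ref{lem:reg}(b). These two events are independent. By \eqref{eq:qmg}, the total probability is at most
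\[
\sum_{s>r\text{ dyadic}}Ce^{-c\sqrt s}\,(s/r)^C\,\wt\pi_j(r,R).
\]
On $\{\Sc\le r\}$, the two arm events coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
Increase $r_0$ so that the ratio in Proposition~\ref{prop:loc} lies in $[1/2,2]$. Then \eqref{eq:qmg} holds for $f$, under every $\Pb_\psi$. Non-dyadic radii follow by monotonicity.
\end{proof}

\subsection{Consequence: a lower bound for four arms}\label{ss:four}

We use the OSSS inequality \cite{OSSS}, which was first applied to these fields in \cite{MV}. If an algorithm determines an event $E$ in a finite product space, then $\mathrm{Var}(\ind_E)\le\sum_i\rho_iI_i$. Here $\rho_i$ is the probability that coordinate $i$ is revealed, and $I_i$ is the probability that resampling it changes $\ind_E$.

\begin{lemma}\label{lem:four}
There is $\kappa>0$ such that $\pi_4^t(r,R)\ge c\,(r/R)^{2-\kappa}$ for all $t\in[0,\ell]$ and $r_0\le r\le R$.
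\end{lemma}

\begin{proof}
In the setting of Section~\ref{ss:cut}, let $E$ be the event that a black path for $g$ crosses $A_{s,8s}$. A white circuit in $A_{3s,5s}$ prevents $E$, so $\Pb(E^c\mid\Fc)\ge c$. Thus $\Eb[\mathrm{Var}(\ind_E\mid\Fc)]\ge c\,\Pb(E)\ge c'$.

Apply OSSS given $\Fc$ to the algorithm of Lemma~\ref{lem:alg}. With $u=\sqrt\delta$, all but $C\delta^{-3/2}$ fixed cells have conditional revealment at most $C\delta^c$. By Lemmas~\ref{lem:piv} and~\ref{lem:reg}, the mean influence of each cell is at most $\pi_4^t(20\delta s,s/2)+Ce^{-c\sqrt s}$. Hence there are $c,\kappa>0$, independent of $\delta$, such that $\pi_4^t(20\delta s,s/2)\ge c\,\delta^{2-2\kappa}$ for $s\ge s(\delta)$.

In other words, $\pi_4^t(r,Mr)\ge cM^{-2+2\kappa}$ for all $M\ge1$ and $r\ge r(M)$. Fix $M$ so large that $cM^\kappa$ exceeds the constant in Theorem~\ref{thm:qm}, and iterate that theorem.
\end{proof}

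\section{Scaling relations}\label{sec:scal}

We estimate the terms of \eqref{eq:russo} in Section~\ref{ss:inf}. We then prove Theorem~\ref{thm:main} along the lines of \cite{Ke}, in Sections~\ref{ss:L} and~\ref{ss:theta}. Because the level may vary in space, we never need to change it near the boundary of an annulus.

Fix a dyadic $r_0$ which is large enough for $1$, $4$ and $j$ arms. Put
\[
\pi_j^\psi(R):=\Pb_\psi(\Ac_j(r_0,R)),\qquad\hat\pi(R):=\sup_\psi\pi_4^\psi(R),\qquad\Phi(R):=R^2\pi_4(R).
\]
By Theorem~\ref{thm:qm} and Lemma~\ref{lem:four}, $\Phi(R)\ge c(R/r)^\kappa\Phi(r)$ for $r_0\le r\le R$. Hence
\begin{equation}\label{eq:sum}
\sum_{|z|\le R}\pi_4(|z|)\le C\,\Phi(R).
\end{equation}

\subsection{Influence of one square}\label{ss:inf}

\begin{lemma}\label{lem:up}
For dyadic $R$ and $|z|\le R/4$, we have $|\Eb_\psi[Z_z\ind_{\Ac_j(r_0,R)}]|\le C\,\hat\pi(|z|)\,\pi_j^\psi(R)$. For large dyadic $R$ and $z\in A_{R/2,4R}$, we have $|\Eb_\psi[Z_z\ind_{\Ac_1(R/8,8R)}]|\le C\,\hat\pi(R)$.
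\end{lemma}

\begin{proof}
Changing the sign of $Z_z$ preserves the law, and it replaces $f$ by $f':=f-2\sqrt{2\pi}Z_zk_z$. So for any event $E$,
\begin{equation}\label{eq:flip}
|\Eb[Z_z\ind_E]|\le\Eb[|Z_z|;\ f\in E,\ f'\notin E].
\end{equation}
Let $s=\Sc\vee r_0$ and $u=\Sc_z\vee r_0$. Then $\Bc(s/2)$ and $\Bc_z(u/2)$ occur, if we read them as the sure event when the argument is $r_0/2$. By Lemma~\ref{lem:reg}, $|Z_z|\le u$, and $f,f',g_z$ are equivalent outside $B_u(z)$.

Take $E=\Ac_j(r_0,R)$, and let $m$ be dyadic with $32m\le|z|\vee1<64m$. Suppose first that $s,u\le m$. By Lemma~\ref{lem:piv}, the event in \eqref{eq:flip} then implies
\[
\Bc(s/2),\quad\wt\Ac_j(8s,m),\quad\Bc_z(u/2),\quad\{\text{four arms for $g_z$ in }A_{8u,m}(z)\},\quad\wt\Ac_j(128m,R).
\]
For fixed $s$ and $u$, these five events involve the noise in disjoint sets. By \eqref{eq:qmg} and Proposition~\ref{prop:loc}, this case contributes at most
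\[
C\sum_{s,u}(su)^Ce^{-c\sqrt s-c\sqrt u}\,\hat\pi(m)\,\pi_j^\psi(R)\le C\,\hat\pi(|z|)\,\pi_j^\psi(R).
\]
If instead $v:=s\vee u>m$, then the independent events $\Bc(v/2)\cup\Bc_z(v/2)$ and $\wt\Ac_j(128v,R)$ occur. This contributes at most $C\sum_{v>m}v^Ce^{-c\sqrt v}\pi_j^\psi(R)$, which suffices because $\hat\pi$ decays at most polynomially.

For $E=\Ac_1(R/8,8R)$, the event in \eqref{eq:flip} implies $\Bc_z(u/2)$ and four arms for $g_z$ in $A_{8u,R/8}(z)$. Summing over $u$ gives the second bound.
\end{proof}

\begin{lemma}\label{lem:low}
For large dyadic $R\le L(\ell)$, we have $\int_0^\ell R^2\,\pi_4^t(r_0,R)\,dt\le C$.
\end{lemma}

\begin{proof}
Let $E$ be the event that $B_R$ has a black left-right crossing, and let $|z|\le R/4$. Say that $B_r(z)$ is pivotal if, within $B_R$, it is joined by black paths to the left and right sides and by white paths to the top and bottom. By Proposition~\ref{prop:sep} and the gluing of Lemma~\ref{lem:glue}, this has probability at least $c\,\wt\pi_4(r,R/4)$ for $g_z$. By Proposition~\ref{prop:loc}, we can fix a large constant $r$ such that
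\[
\Pb_t(B_r(z)\text{ is pivotal for }f,\ \Sc_z\le r)\ge c\,\pi_4^t(r_0,R).
\]

Since $k_z>0$, given the noise orthogonal to $Z_z$, the event $E$ has the form $\{Z_z>\zeta\}$. On the event above, $|Z_z|\le r$ and $|f|\le2r$ on $B_r(z)$. So for a constant $M$, raising $Z_z$ to $M$ makes $B_r(z)$ black and keeps the black paths. Lowering it to $-M$ makes the box white and keeps the white paths. Hence $|\zeta|\le M$ on that event, and
\[
\Eb_t[Z_z\ind_E]=(2\pi)^{-1/2}\,\Eb_t[e^{-\zeta^2/2}]\ge c\,\pi_4^t(r_0,R).
\]
Raising the level everywhere increases $\Pb(E)$ at least as much as raising $\psi_z$ for $|z|\le R/4$ only. By \eqref{eq:russo}, the increasing function $t\mapsto\Pb_t(E)$ therefore has derivative at least $cR^2\pi_4^t(r_0,R)$ almost everywhere. It is bounded by $1$.
\end{proof}

\subsection{Stability and correlation length}\label{ss:L}

\begin{proposition}\label{prop:stab}
For small $\ell>0$, the length $L=L(\ell)$ is finite and $\ell\,\Phi(L)\asymp1$. Moreover, $\pi_j^\psi(R)\asymp\pi_j(R)$ uniformly in $\psi\in[0,\ell]^{\Zb^2}$ and $R\le L$.
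\end{proposition}

\begin{proof}
\textbf{Step 1: Stability on small scales.} For a small constant $\eta$, let $R_*$ be the largest dyadic $R\le L$ such that $\ell\,\Phi(R')\le\eta$ for all dyadic $R'\in[r_0,R]$. It is finite because $\Phi\to\infty$, and it tends to infinity as $\ell\searrow0$.

Let $R\le R_*$ be dyadic, and let $\psi'_z=\psi_z\ind_{|z|\le R/4}$. The event $\wt\Ac_j(r_0,R/8)$ has the same probability under $\Pb_\psi$ and $\Pb_{\psi'}$. By Section~\ref{ss:loc}, $\pi_j^\psi(R)/\pi_j^{\psi'}(R)\in[C_j^{-1},C_j]$ for a constant $C_j$. By \eqref{eq:russo} along $t\psi'$ and Lemma~\ref{lem:up},
\begin{equation}\label{eq:log}
\Big|\log\frac{\pi_j^{\psi'}(R)}{\pi_j(R)}\Big|\le C\ell\sum_{|z|\le R/4}\hat\pi(|z|).
\end{equation}
Take $j=4$, and suppose that $\hat\pi\le eC_4\pi_4$ at all dyadic radii below $R$, which is trivial up to $r_0$. By \eqref{eq:sum}, the right side of \eqref{eq:log} is at most $C'C_4\eta$. Choose $\eta$ to make this at most $1$. Then $\hat\pi(R)\le eC_4\pi_4(R)$. By induction this holds up to $R_*$, and \eqref{eq:log} gives $\pi_j^\psi(R)\asymp\pi_j(R)$ for every $j$ and $R\le R_*$.

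\medskip
\textbf{Step 2: Upper bound on $L$.} If $R_*<L$, then $\ell\,\Phi(R_*)\ge\ell\,\Phi(2R_*)/4>\eta/4$. For dyadic $R\in[R_*,L]$ and $t\le\ell$, Theorem~\ref{thm:qm}, Lemma~\ref{lem:four} and Step 1 give
\[
R^2\pi_4^t(r_0,R)\gtrsim(R/R_*)^\kappa R_*^2\,\pi_4^t(r_0,R_*)\gtrsim(R/R_*)^\kappa/\ell.
\]
By Lemma~\ref{lem:low}, $R/R_*$ is bounded. So $L\le CR_*$ in all cases. This gives $\ell\,\Phi(L)\le C$, and it extends Step 1 to all radii up to a fixed multiple of $L$.

\medskip
\textbf{Step 3: Lower bound on $L$.} Let $E$ be the event that a white path crosses $A_{L/8,8L}$. By \cite{BG}, $\Pb_0(E)\ge c_2$ for an absolute constant $c_2$, and we require $\eps_0\le c_2/2$. Let $\psi_z=\ell\,\ind_{z\in A_{L/2,4L}}$. On $A_{L,2L}$, the field $g$ has the same law under $\Pb_\psi$ and $\Pb_\ell$. So $\Pb_\psi(E)\le\eps_0+o(1)$, by Lemma~\ref{lem:reg} and the definition of $L$. By \eqref{eq:russo} and the second part of Lemma~\ref{lem:up},
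\[
c_2/4\le\Pb_0(E)-\Pb_\psi(E)\le C\ell L^2\hat\pi(L)\le C\ell\,\Phi(L).\qedhere
\]
\end{proof}

\subsection{Consequence: density and mean cluster size}\label{ss:theta}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first relation is part of Proposition~\ref{prop:stab}. The comparison of $\pi_j^\ell(r,R)$ with $\pi_j^0(r,R)$ follows from the same proposition and Theorem~\ref{thm:qm}. It remains to treat $\theta$ and $\chi$.

\medskip
\textbf{Step 1: Beyond the correlation length.} Let $w(n)$ be the probability at level $\ell$ that a white path crosses $A_{n,2n}$. A crossing of $A_{16n,32n}$ crosses two annuli $A_{n,2n}(z)$ and $A_{n,2n}(z')$, with $z\in\partial B_{16n}$ and $z'\in\partial B_{32n}$ both in $n\Zb^2$. By \eqref{eq:dec}, $w(16n)\le C_*w(n)^2+Ce^{-c\sqrt n}$ with $C_*$ absolute. We require $2C_*\eps_0\le16^{-3}$. For $L$ large, induction gives
\begin{equation}\label{eq:w}
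w(16^kL)\le16^{-3k}\eps_0,\qquad k\ge0.
\end{equation}

\textbf{Step 2: Density.} By Proposition~\ref{prop:stab}, $\theta(\ell)\le\pi_1^\ell(r_0,L)\lesssim\pi_1(L)$. Conversely, let $n_k=16^kL$. Let $F_k$ be the event that there are a black circuit around the origin in $A_{4n_k,8n_k}$ and a black crossing of $A_{4n_k,128n_k}$. By duality and \eqref{eq:w}, $\Pb_\ell(F_k^c)\le Cw(n_k)$ is summable, uniformly in $\ell$. Also $\Pb_\ell(F_k)\ge\Pb_0(F_k)\ge c$. If all $F_k$ occur, $B_{r_0}$ is black and a black path crosses $A_{r_0,8L}$, then the cluster of the origin is unbounded. FKG gives $\theta(\ell)\gtrsim\pi_1(L)$.

\medskip
\textbf{Step 3: Mean cluster size.} We have $\chi(\ell)=\int\tau(x)\,dx$, where $\tau(x)$ is the probability that a white path joins $0$ to $x$. For $|x|\le L/4$, such a path is provided by white arms from $0$ and from $x$ to distance $2L$, together with a white circuit in $A_{L/2,L}$. By FKG and Proposition~\ref{prop:stab}, $\tau(x)\gtrsim\pi_1(L)^2$. This is the lower bound.

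For $|x|\le100L$, the path gives arms to distance of order $|x|$ around both points, so $\tau(x)\lesssim\pi_1(|x|)^2$ by \eqref{eq:dec}. At level $0$, FKG and color symmetry give $\pi_1^0(r,R)^2\ge\pi_4^0(r,R)\ge c(r/R)^{2-\kappa}$. With Theorem~\ref{thm:qm}, this region therefore contributes at most $CL^2\pi_1(L)^2$, a quantity which is bounded below.

For $|x|>100L$, let $n_k$ be maximal with $n_k\le|x|/100$. The path gives arms to distance $L$ around both points. It also crosses $A_{n_k,2n_k}(z)$ for one of boundedly many lattice points $z$ near $\partial B_{|x|/2}$. By \eqref{eq:dec} and \eqref{eq:w},
\[
\tau(x)\le C\,\pi_1(L)^2\,(L/|x|)^3+Ce^{-c\sqrt{|x|}}.
\]
The integral of the right side over $|x|>100L$ is again at most $CL^2\pi_1(L)^2$.
\end{proof}

\end{document}
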